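\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}

\newcommand{\pp}{\partial}
\newcommand{\vep}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\rest}{\mathbin{\llcorner}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

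\title{Global-in-time limits of the damped Gross-Pitaevskii equation on closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the limits of the damped Gross-Pitaevskii equation on a closed Riemannian manifold of any dimension $N\ge3$, for all times and for arbitrary data of logarithmic energy. The limiting energy is the sum of a diffuse part, governed by a linear heat equation, and a rectifiable part of codimension $2$. The latter moves, in the sense of Brakke, by a combination of mean curvature and skew mean curvature. For filaments of unit density this is Schwarz's equation for superfluid vortex tangles, and the description continues through reconnections and other singularities. When the damping tends to zero slowly, the limit is a generalized binormal curvature flow in the sense of Jerrard and Smets. No parabolic monotonicity formula is used. Its place is taken by a clearing out theorem for the elliptic equation with an $L^2$ right-hand side, valid in every dimension.
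\end{abstract}

\section{Introduction}

Let $(M,g)$ be a closed Riemannian manifold of dimension $N\ge3$, and write $m\coloneqq N-2$ and $\ell\coloneqq|\log\vep|$. In this paper we study, as $\vep\to0^+$, complex-valued solutions of
\begin{equation}\label{DGP}\tag*{$\mathrm{(DGP)}_\vep$}
\begin{cases}
\alpha_\vep\bigl(\pp_tu_\vep+\dd u_\vep(Y)\bigr)-i\beta_\vep\ell\,\pp_tu_\vep
=\Delta u_\vep+\dfrac1{\vep^2}u_\vep(1-|u_\vep|^2),\\
u_\vep(\cdot,0)=u_\vep^0 .
\end{cases}
\end{equation}
Here $\alpha_\vep>0$, $\beta_\vep\in\R$, and $Y$ is a given vector field on $M$, smooth in $(x,t)\in M\times[0,\infty)$. Our only assumption on the data is that, for a fixed $M_0$,
\begin{equation}\label{H0}\tag{$\mathrm H_0$}
\calE_\vep(u_\vep^0)\le M_0\ell,
\end{equation}
where
\[
\calE_\vep(u)\coloneqq\int_Me_\vep(u),\qquad
e_\vep(u)\coloneqq\frac12|\dd u|^2+\frac{(1-|u|^2)^2}{4\vep^2}.
\]
For $\beta_\vep=0$ and $Y=0$ this is the parabolic Ginzburg-Landau equation. For $\alpha_\vep=0$ and $\beta_\vep=1$ it would be the Gross-Pitaevskii equation on the time scale of filament motion. In between it models a superfluid in contact with a normal fluid of velocity $Y$, with a damping term that goes back to Pitaevskii \cite{Pit}.

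The parabolic case is well understood. Convergence to smooth mean curvature flow for well-prepared data was proved in \cite{JS1,Lin}. Ambrosio and Soner \cite{AS} obtained a Brakke flow past singularities, assuming a lower density bound. Bethuel, Orlandi, and Smets \cite{BOS2} proved this bound in $\R^N$ under \eqref{H0} alone and separated the vortex energy from the energy of the phase. Colinet \cite{Col} carried their theorem over to closed manifolds. Both proofs rest on the Gaussian monotonicity formula and on pointwise bounds that come from the maximum principle.

Neither tool is available once $\beta_\vep\ne0$, and much less is known. In dimension two the motion of point vortices was derived in \cite{Mio,KMMS}. For the undamped equation in higher dimensions, Jerrard \cite{Jer} treated round spheres, and del Pino, Juneman, Musso, and Wei \cite{dPJMW} recently constructed solutions in $\R^3$ that follow a given smooth embedded binormal flow. Jerrard and Smets \cite{JSm} introduced a weak binormal flow that allows for reconnections. We know of no earlier analogue of the theorem of \cite{BOS2} for $N\ge3$ and $\beta_\vep\neq0$, even when $\beta_\vep\ell$ is a fixed constant.

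Our main result supplies one. We use the energy measures and the Jacobian $2$-form
\[
\mu_\vep^t\coloneqq\frac{e_\vep(u_\vep(\cdot,t))}{\ell}\vol_g,\qquad Ju\coloneqq\dd u^1\wedge\dd u^2 .
\]
Solutions are understood in the energy class of Section \ref{Prelim}, in which they exist globally.

\begin{theorem}\label{Main}
Suppose that $\alpha_\vep\to\alpha\in(0,\infty)$ and $\beta_\vep\to\beta\in\R$, and let $u_\vep$ solve \ref{DGP} and satisfy \eqref{H0}. Along a subsequence, there are measures $\mu^t$, $2$-form valued measures $J^t$, a harmonic $1$-form $\gamma$, and a smooth function $\phi$ on $M\times(0,\infty)$ with the following properties.
\begin{enumerate}
\item\label{I1} For every $t\ge0$ we have $\mu_\vep^t\rightharpoonup\mu^t$ as measures and $Ju_\vep(\cdot,t)\to J^t$ as distributions. Each $J^t/\pi$ is an integral cycle, and $t\mapsto J^t$ is weakly continuous on $[0,\infty)$.
\item\label{I2} With $\xi\coloneqq\dd\phi+\gamma$ we have $\alpha(\pp_t\phi+\xi(Y))=\Delta\phi$. For every $t>0$,
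\[
\mu^t=\tfrac12|\xi|^2\vol_g+\nu^t,\qquad \nu^t\ge|J^t| .
\]
\item\label{I3} For almost every $t>0$ there is an $m$-rectifiable set $\Sigma^t$, with an orthonormal conormal frame $n^1,n^2$, such that
\[
\nu^t=\Theta\,\calH^m\rest\Sigma^t,\qquad J^t=\pi q\,n^1\wedge n^2\,\calH^m\rest\Sigma^t .
\]
Here $q$ takes values in $\{0,1,2,\dots\}$ and $\Theta\ge\max\{\eta_*,\pi q\}$, where $\eta_*>0$ depends only on $(M,g)$.
\item\label{I4} For almost every $t>0$ the measure $\nu^t$ has a generalized mean curvature $H\in L^2(\nu^t)$, which is normal to $\Sigma^t$. Let $\calR$ be the rotation of the normal plane taking $n^1$ to $n^2$, let $Y^\perp$ be the normal part of $Y$, and define the normal field $v$ by
\begin{equation}\label{Law}
\alpha(v-Y^\perp)-\beta\,\frac{\pi q}{\Theta}\,\calR v=H .
\end{equation}
Then $v\in L^2(\nu^t\dd t)$ on bounded time intervals.
\item\label{I5} Both $\nu^t$ and $J^t$ move with velocity $v$. That is, for all $0<t_1<t_2$ and all non-negative $\chi\in C^1(M)$,
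\begin{equation}\label{Brakke}
\nu^{t_2}(\chi)-\nu^{t_1}(\chi)\le\int_{t_1}^{t_2}\!\!\int_M\ip{\nabla\chi-\chi H,v}\,\dd\nu^t\dd t,
\end{equation}
and $\pp_tJ^t+\dd(\iota_vJ^t)=0$ in the sense of distributions.
\end{enumerate}
\end{theorem}

If $\beta=0$ and $Y=0$ then $\alpha v=H$, and \eqref{Brakke} is Brakke's inequality for mean curvature flow. This covers the complex Ginzburg-Landau equation with a fixed complex relaxation constant. If $N=3$ and $\beta=1$, then on a filament with $\Theta=\pi q$, unit tangent $\tau$, and binormal velocity $v_b=\tau\times H$, the law \eqref{Law} reads
\[
v=v_b+\frac{\alpha}{1+\alpha^2}\,\tau\times(Y-v_b)-\frac{\alpha^2}{1+\alpha^2}\,\tau\times\bigl(\tau\times(Y-v_b)\bigr).
\]
This is the local induction equation with mutual friction on which Schwarz \cite{Sch} based his theory of superfluid turbulence. We do not claim that $\Theta=\pi q$ in general. Pigati and Stern \cite{PS} showed that even for stationary solutions in a ball $\Theta/\pi$ need not be an integer. Note that the inequality $\nu^t\ge|J^t|$ and the continuity of $J^t$ prevent the flow from vanishing suddenly while $J^t\neq0$.

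We can also let the damping vanish. By an \emph{oriented varifold} we mean a Radon measure on the bundle of unit simple $2$-covectors $n=n^1\wedge n^2$ over $M$. We write $\dv_n$ for the divergence along the $m$-plane annihilated by $n^1$ and $n^2$.

\begin{theorem}\label{Vanishing}
There is a positive function $\alpha_*(\vep)\to0$, depending only on $(M,g)$, $Y$, and $M_0$, with the following property. Suppose that $\beta_\vep=1$, $\alpha_\vep\to0$, and $\alpha_\vep\ge\alpha_*(\vep)$, and let $u_\vep$ solve \ref{DGP} and satisfy \eqref{H0}. Then, along a subsequence, $Ju_\vep(\cdot,t)\to J^t$ for every $t\ge0$, where $J^t/\pi$ is an integral cycle. Moreover, there is a measurable family of oriented varifolds $\calV^t$, of mass at most $\limsup\calE_\vep(u^0_\vep)/\ell$, such that for every smooth $2$-form $\zeta$ and every $t\ge0$
\begin{equation}\label{GBCF}
\int\ip{\zeta,n}\,\dd\calV^t=J^t(\zeta)=J^0(\zeta)-\int_0^t\!\!\int\dv_n(\dd^*\zeta)\,\dd\calV^s\dd s .
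\end{equation}
\end{theorem}

For $N=3$, \eqref{GBCF} is the Riemannian form of the identity that defines generalized binormal curvature flows in \cite{JSm}. If the data are well-prepared, meaning that $\calE_\vep(u_\vep^0)/\ell\to|J^0|(M)$, then $J^t/\pi$ is a weak binormal curvature flow in their sense for all time. The rate $\alpha_*$ is not explicit, and the case $\alpha_\vep=0$ is not covered.

The proof departs from \cite{BOS2,Col} in three ways.
\begin{itemize}
\item At almost every time we regard $u_\vep$ as a solution of the elliptic equation with a right-hand side bounded in $L^2$ by a power of $\ell$. This is the viewpoint of R\"oger and Sch\"atzle \cite{RS} and Mugnai and R\"oger \cite{MR} for the Allen-Cahn equation in dimensions two and three. It is the reason why, unlike \cite{BOS2,Col}, we describe $\nu^t$ only for almost every $t$.
\item Below the scale $\ell^{-3}$ this right-hand side is small on average. In high dimensions it gives no pointwise control of $u_\vep$, so clearing out has to be formulated as an integral estimate.
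\item Above the scale $\ell^{-3}$ the right-hand side is not small. However, the force exerted by its large part is a component of the space-time Jacobian, so it is controlled by the estimate of Jerrard and Soner \cite{JS2}. Density bounds can then be carried up to the unit scale at most points, by the covering argument of Allard's compactness theorem \cite{All}.
\end{itemize}

The main intermediate result is the following clearing out theorem, in which
\[
ju\coloneqq u\times\dd u,\qquad k(u)\coloneqq\frac{ju}{\max\{|u|^2,1/4\}} .
\]

\begin{theorem}\label{Clearing}
There are $\eta,\vep_0,C>0$, depending only on $(M,g)$, with the following property. Let $\vep<\vep_0$, $u\in H^2\cap L^6(M;\C)$, and $f\coloneqq\Delta u+\vep^{-2}u(1-|u|^2)$. Suppose that $\vep^{1/100}\le r\le\ell^{-1}$ and
\[
\int_{B_r(x)}e_\vep(u)\le\eta\,r^m\ell .
\]
Then there is a $1$-form $h$ on $B_{r/32}(x)$, whose coefficients in normal coordinates at $x$ are Euclidean harmonic functions, such that
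\[
\int_{B_{r/32}(x)}\Bigl(|k(u)-h|^2+\bigl|e_\vep(u)-\tfrac12|k(u)|^2\bigr|\Bigr)
\le C\int_{B_r(x)}\Bigl(\frac{e_\vep(u)}{\ell}+\ell^2r^2|f|^2\Bigr).
\]
\end{theorem}

For $f=0$ this is a form of the $\eta$-ellipticity theorem of \cite{LR,BBO}, which was extended to certain first order perturbations in \cite{BOS1}. We keep the scheme of \cite{BBO}, which combines a Hodge decomposition with the elliptic monotonicity formula, but we use no pointwise bound on $u$ or $\dd u$.

Theorem \ref{Clearing} is proved in Section \ref{Sec:Clearing}, using the estimates of Section \ref{Toolbox}. In Section \ref{Sec:Decomp} we split off the phase and prove the lower density bound. Theorems \ref{Main} and \ref{Vanishing} are proved in Section \ref{Sec:Limit}.

\section{Preliminaries}\label{Prelim}

We identify vectors and covectors using $g$, and we write $B_s(x)$ for geodesic balls. For $z,z'\in\C$ we let $\ip{z,z'}$ be the real inner product and $z\times z'\coloneqq\ip{iz,z'}$. We usually drop the index $\vep$ and set
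\[
w\coloneqq1-|u|^2,\quad V\coloneqq\frac{w^2}{4\vep^2},\quad e\coloneqq e_\vep(u),\quad k\coloneqq k(u),\quad f\coloneqq\Delta u+\frac{wu}{\vep^2}.
\]
Note that $|k|\le2|\dd u|$ and $|ju-k|\le|w||k|$.

If $u\in H^1\cap L^4$ and $f\in L^2$, then testing with $\min\{|u|^2,L\}u$ and letting $L\to\infty$ shows that $|u|^3$ and $|u||\dd u|$ lie in $L^2$. Hence $u\in H^2\cap L^6$, which justifies the integrations by parts below. The stress tensor $T\coloneqq e\,g-\dd u\otimes\dd u$ satisfies
\begin{equation}\label{Stress}
-e\,g\le T\le e\,g,\qquad\tr T=me+2V,\qquad\dv T=-\ip{f,\dd u},
\end{equation}
and we have $\dv ju=u\times f$.

By a \emph{solution} of \ref{DGP} we mean a distributional solution such that, on bounded time intervals, $u\in L^\infty_t(H^1\cap L^4)$ and $\pp_tu\in L^2_tL^2$. By the previous paragraph it also belongs to $L^2_tH^2\cap L^6_tL^6$. Set $D_tu\coloneqq\pp_tu+\dd u(Y)$ and $K\coloneqq\pp_tu\times\dd u$. For Lipschitz functions $\chi$ and vector fields $X$ on $M$ we then have
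\begin{align}
\frac{\dd}{\dd t}\int_M\chi e&=-\int_M\bigl(\alpha_\vep\chi\ip{D_tu,\pp_tu}+\ip{\pp_tu,\dd u(\nabla\chi)}\bigr),\label{IdE}\\
\int_MT:\nabla X&=\alpha_\vep\int_M\ip{D_tu,\dd u(X)}-\beta_\vep\ell\int_MK(X),\label{IdS}\\
\dv ju&=\alpha_\vep\,u\times D_tu+\tfrac12\beta_\vep\ell\,\pp_tw,\label{IdC}\\
\pp_tju&=\dd(u\times\pp_tu)+2K,\qquad\pp_tJu=\dd K.\label{IdJ}
\end{align}
Taking $\chi=1$ in \eqref{IdE} and using Gronwall's inequality gives
\begin{equation}\label{Energy}
\calE_\vep(u(\cdot,t))+\frac{\alpha_\vep}2\int_0^t\!\!\int_M|\pp_tu|^2\le\exp\Bigl(\alpha_\vep t\sup_{M\times[0,t]}|Y|^2\Bigr)\calE_\vep(u^0).
\end{equation}
Galerkin approximations by eigenfunctions of $\Delta$ obey the same bound, so a global solution exists for every $u^0\in H^1\cap L^4$. We do not need uniqueness.

We use three known results. An \emph{integral cycle} is a closed $2$-form valued measure $q\,n^1\wedge n^2\,\calH^{\dim-2}\rest\Gamma$, where $\Gamma$ is rectifiable of codimension $2$, $n^1,n^2$ is an orthonormal conormal frame, and $q$ is integer valued.

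\begin{itemize}
\item[(A)] \cite[Theorem 2.1]{JS2}. There is $a_0>0$ such that, for a bounded open set $U\subset\R^2$, $u\in H^1(U;\C)$, $\varphi\in C^{0,1}_c(U)$, and $\mu=\ell^{-1}e_\vep(u)\,\dd x$,
\[
\Bigl|\int\varphi\,Ju\Bigr|\le2\|\varphi\|_\infty\,\mu(\spt\varphi)+C_U\vep^{2a_0}\|\varphi\|_{C^{0,1}}\bigl(1+\mu(\spt\varphi)\bigr).
\]
\item[(B)] \cite{JS2,ABO}. In any dimension, if $\ell^{-1}e_\vep(u_\vep)\vol\rightharpoonup\mu$, then a subsequence of $Ju_\vep$ converges in distributions to some $J$ such that $J/\pi$ is an integral cycle and $|J|\le\mu$.
\item[(C)] \cite[Theorem 3.8]{AS}. Let $\nu$ be a Radon measure and $A$ a measurable field of symmetric endomorphisms with $-I\le A\le I$ and $\tr A\ge m$. Suppose that $\dv(A\nu)$ is a Radon measure and that the upper $m$-density of $\nu$ is positive $\nu$-almost everywhere. Then $\nu$ is $m$-rectifiable.
\end{itemize}
These are Euclidean statements. Result (B) passes to manifolds by using small normal charts. Result (C) does so by an isometric embedding, which changes $\dv(A\nu)$ by a bounded multiple of $\nu$.

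In (C), $A$ is the orthogonal projection onto the tangent plane almost everywhere. Indeed, blowing up $\dv(A\nu)$ at a typical point shows that $A$ annihilates the two normal directions, and then $A\le I$ and $\tr A\ge m$ determine $A$.

We need (A) in the following weighted form. The second inequality is a non-sharp version of the product estimate of Sandier and Serfaty \cite{SS}.

\begin{lemma}\label{Jac}
Let $u$ be as in Theorem \ref{Main} and let $t_*<\infty$. For $t\le t_*$ and every Lipschitz $2$-form $\zeta$ on $M$,
\begin{equation}\label{Jac1}
\Bigl|\int_{M\times\{t\}}\ip{Ju,\zeta}\Bigr|\le C\int_M|\zeta|\,\dd\mu_\vep^t+C\vep^{a_0}\|\zeta\|_{C^{0,1}} .
\end{equation}
For $\lambda>0$ and every time-dependent vector field $X$ that is Lipschitz and compactly supported in $M\times(0,t_*)$,
\begin{equation}\label{Jac2}
\Bigl|\iint K(X)\Bigr|\le\frac C\ell\iint|X|\Bigl(\lambda|\pp_tu|^2+\frac e\lambda\Bigr)+C_\lambda\vep^{a_0}\|X\|_{C^{0,1}},
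\end{equation}
where $C$ does not depend on $\lambda$.
\end{lemma}

\begin{proof}
Let $\varphi\ge0$ be as in (A), and set $L=\lceil\vep^{-a_0}\rceil$ and $b=\|\varphi\|_\infty/L$. Apply (A) to the layers $\min\{(\varphi-jb)_+,b\}$, $0\le j<L$. Since $\sum_jb\,\mu(\{\varphi\ge jb\})\le\int\varphi\,\dd\mu+b\mu(U)$, we get
\[
\Bigl|\int\varphi\,Ju\Bigr|\le2\int\varphi\,\dd\mu+C_U\vep^{a_0}\|\varphi\|_{C^{0,1}}(1+\mu(U)).
\]
Now take a partition of unity on $M$, split each coefficient into its positive and negative parts, integrate over coordinate $2$-planes, and use \eqref{Energy}. For \eqref{Jac2} use the planes containing the time direction, after the substitution $t=\lambda t'$.
\end{proof}

\section{Toolbox}\label{Toolbox}

In this section and the next, $u\in H^2\cap L^6(M;\C)$ is arbitrary, all radii are smaller than a fixed $s_0=s_0(M,g)\le1$, and constants depend only on $(M,g)$. We use the scale invariant quantities
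\[
F(x,s)\coloneqq\frac1{s^m}\int_{B_s(x)}e,\qquad P(x,s)\coloneqq\frac1{s^m}\int_{B_s(x)}V,\qquad Q(x,s)\coloneqq\frac{s^2}{s^m}\int_{B_s(x)}|f|^2 .
\]
Let $X=\nabla\frac12\dist(x,\cdot)^2$, so that $\nabla X=g+O(s^2)$ on $B_s(x)$. Integrating $\dv(T(X,\cdot))$ over $B_s(x)$ and using \eqref{Stress} gives the elliptic monotonicity formula
\begin{equation}\label{Mono}
s\,\pp_sF\ge2P-Cs^2F-\sqrt{2FQ}\qquad\text{for almost every }s .
\end{equation}
Given a ball $B_R(x)$, we define its \emph{bad set} by
\[
\calB(x,R)\coloneqq\{y\in B_{R/2}(x):\ Q(y,s)>s/R\text{ for some }s\le R/2\}.
\]
The first lemma says that monotonicity is effective off the bad set and that the bad set carries little energy.

\begin{lemma}\label{Bad}
Write $F=F(x,R)$, $Q=Q(x,R)$, and $\calB=\calB(x,R)$. For $y\in B_{R/2}(x)\setminus\calB$,
\begin{equation}\label{Good}
\sup_{s\le R/2}F(y,s)+\int_0^{R/2}P(y,s)\,\frac{\dd s}s\le C(1+F).
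\end{equation}
Moreover,
\begin{equation}\label{BadEst}
R^{-m}\int_{\calB}e\le C(1+F)Q,\qquad R^{-N}\vol_g(\calB)\le CQ .
\end{equation}
\end{lemma}

\begin{proof}
At radii where $Q(y,s)\le s/R$, \eqref{Mono} gives
\begin{equation}\label{Mono2}
\pp_sF(y,s)\ge\frac{2P(y,s)}s-\bigl(Cs+(sR)^{-1/2}\bigr)(1+F(y,s)).
\end{equation}
Since $F(y,R/2)\le2^mF$, Gronwall's inequality yields \eqref{Good}.

Estimate \eqref{BadEst} is trivial unless $Q$ is smaller than a fixed constant. In that case, for $y\in\calB$, the supremum $s_y$ of the radii $s\le R/2$ with $Q(y,s)>s/R$ is at most $R/10$. As \eqref{Mono2} holds above $s_y$, we have $F(y,5s_y)\le C(1+F)$. As $Q(y,s_y)\ge s_y/R$, we have
\[
s_y^m\le R^2\int_{B_{s_y}(y)}|f|^2 .
\]
By Vitali's lemma there are disjoint balls $B_{s_{y_i}}(y_i)$ whose fivefold dilates cover $\calB$. Then $\sum_is_{y_i}^m\le R^mQ$, and \eqref{BadEst} follows.
\end{proof}

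The second lemma replaces the bounds $|u|\le C$ and $|\dd u|\le C/\vep$. Set $w_-\coloneqq(|u|^2-1)_+$ and
\[
p\coloneqq V+w_-|\dd u|^2+\vep^2\bigl(|\nabla^2u|^2+|\dd u|^2+|f|^2\bigr).
\]

\begin{lemma}\label{Second}
For $s\ge\vep$ and every measurable $b\colon M\to[0,1]$,
\begin{align}
s^{-m}\int_{B_{s/2}(x)}p&\le CP(x,s)+C\frac{\vep^2}{s^2}\bigl(F(x,s)+Q(x,s)\bigr),\label{pEst}\\
\int_{B_s(x)}b\,|\dd u|^2&\le C\int_{B_{s+2\vep}(x)}\Bigl(p+\frac b{\vep^2}\Bigr).\label{bEst}
\end{align}
\end{lemma}

\begin{proof}
Let $\chi$ be a cutoff function for $B_{3s/4}(x)$ in $B_s(x)$. Pairing $f$ with $-\chi^2w_-u$ gives
\[
\int\chi^2\Bigl(w_-|\dd u|^2+\frac{|\dd w_-|^2}2+\frac{w_-^2|u|^2}{\vep^2}\Bigr)
=-\int\chi^2w_-\ip{f,u}-\int\chi w_-\ip{\dd\chi,\dd w_-}.
\]
By Young's inequality the left-hand side is at most $C\int_{B_s}(\vep^2|f|^2+V)$. Since $w^2|u|^2\le w^2+w_-^2|u|^2$, the same bound holds for $\vep^2\int\chi^2|\Delta u|^2$. The interior estimate
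\[
\int_{B_{s/2}}|\nabla^2u|^2\le C\int_{B_{3s/4}}\bigl(|\Delta u|^2+s^{-2}|\dd u|^2\bigr)
\]
now gives \eqref{pEst}.

For \eqref{bEst} it suffices, by a covering argument, to prove the inequality with both integrals taken over one ball $B$ of radius $\vep$. Work in normal coordinates and let $c$ be the average of $\dd u$ over $B$. Poincar\'e's inequality gives $\int_B|\dd u-c|^2\le C\int_Bp$. Interpolation and the inequality $|u|^2\le2+w^2$ give
\[
|B||c|^2\le C\int_B\bigl(p+\vep^{-2}|u|^2\bigr)\le C\int_Bp+C\vep^{-2}|B| .
\]
Hence $\int_Bb|c|^2\le C\int_B(p+\vep^{-2}b)$, as required.
\end{proof}

The last tool estimates a Riesz potential on a set where only one potential is known to be bounded. For a finite measure $\sigma\ge0$ on $\R^N$ let $I_j\sigma(x)\coloneqq\int|x-y|^{j-N}\dd\sigma(y)$.

\begin{lemma}\label{Riesz}
For every non-empty measurable $G\subset\R^N$,
\[
\int_G(I_1\sigma)^2\le C\sigma(\R^N)\sup_GI_2\sigma .
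\]
\end{lemma}

\begin{proof}
By lower semicontinuity of $I_2\sigma$ we may assume that $G$ is closed. Set
\[
\Gamma(y,z)\coloneqq\int_G|x-y|^{1-N}|x-z|^{1-N}\dd x,
\]
so that $\Gamma(y,z)\le C|y-z|^{2-N}$. Let $y'$ be a point of $G$ nearest to $y$, and let $\rho=|y-y'|$. If $\rho>0$, then splitting the integral according to whether $|x-z|\le\rho$ shows that also $\Gamma(y,z)\le C\rho^{2-N}$. Since $|y'-z|\le2\max\{\rho,|y-z|\}$, we get $\Gamma(y,z)\le C|y'-z|^{2-N}$. Thus $\int\Gamma(y,z)\,\dd\sigma(z)\le C\sup_GI_2\sigma$. Integrate in $y$.
\end{proof}

\section{Clearing Out Proof}\label{Sec:Clearing}

Throughout this section $a\coloneqq\min\{|w|,1\}$.

\subsection{Harmonic approximation}

\begin{proposition}\label{Harmonic}
Let $s\ge100\vep$, evaluate $F,P,Q$ at $(x,s)$, and set
\[
D\coloneqq P+Q+\bigl((\vep/s)^2+s^2\bigr)F .
\]
There is a $1$-form $h$ on $B_{s/16}(x)$, with harmonic coefficients in normal coordinates at $x$, such that
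\begin{equation}\label{HarmEst}
s^{-m}\int_{B_{s/16}(x)}\Bigl(|k-h|^2+\bigl|e-\tfrac12|k|^2\bigr|\Bigr)\le C(1+F)D+C\sqrt{FD}.
\end{equation}
\end{proposition}

\begin{proof}
If $D\ge1$ take $h=0$. Otherwise, rescale normal coordinates so that $B_s(x)$ becomes the unit ball $B_1$, and write $\vep$ for $\vep/s$. The metric is then within $Cs^2$ of the Euclidean one. By Lemma \ref{Second},
\begin{equation}\label{Small}
\int_{B_{1/2}}p+\int_{B_{1/4}}a^2|\dd u|^2\le CD,\qquad\text{and hence}\qquad\int_{B_{1/4}}a|\dd u|^2\le C\sqrt{FD}.
\end{equation}

\emph{Step 1: The modulus.} Let $\Psi\colon\C\to\R$ be smooth, equal to $1-|z|^2$ for $|z|\le2$, and constant for $|z|\ge3$. Then $|\Psi(u)|\le Ca$. Where $\frac12\le|u|\le2$ we have $|\dd u|^2=|\dd|u||^2+|u|^2|k|^2$, and elsewhere $a\ge\frac34$. Therefore
\[
\bigl|e-\tfrac12|k|^2\bigr|\le V+C|\dd(\Psi(u))|^2+Ca|\dd u|^2 .
\]
Integrating by parts against a cutoff function gives
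\[
\int_{B_{1/8}}|\dd(\Psi(u))|^2\le C\int_{B_{1/4}}a\bigl(|\Delta u|+|\dd u|+|\dd u|^2\bigr)\le C\int_{B_{1/4}}\bigl(p+a|\dd u|^2\bigr).
\]
Together with \eqref{Small} this bounds the second term in \eqref{HarmEst}.

\emph{Step 2: Decomposition of $k$.} We have $k=j\hat u$ for $\hat u=u/\max\{|u|,\frac12\}$. Hence $\dd k=2J\hat u$, which vanishes almost everywhere on $\{|u|\ge\frac12\}$. Define
\[
\sigma\coloneqq\bigl(|\dd u|^2\mathbf 1_{\{|u|<1/2\}}+p\bigr)\mathbf 1_{B_{1/8}},\qquad\text{so that}\qquad\int\sigma\le CD .
\]
On $B_{1/8}$ we have $|\dd k|\le C\sigma$. Also $|ju-k|^2\le C(a^2+w_-)|\dd u|^2$, and $|u||f|\le Cp$ where $|u|>2$. Thus the equation $\dv ju=u\times f$ can be written on $B_{1/8}$, with Euclidean divergences, as
\[
\dv_0k=\dv_0k'+f'+f'',\qquad\int_{B_{1/8}}\bigl(|k'|^2+|f'|^2\bigr)\le CD,\qquad|f''|\le C\sigma .
\]
Here $k'_i=k_i-\sqrt{\det g}\,g^{ij}(ju)_j$, and $f'$, $f''$ are the parts of $\sqrt{\det g}\,u\times f$ on $\{|u|\le2\}$ and $\{|u|>2\}$.

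The Euclidean Laplacian satisfies $\Delta_0k_i=\pp_i\dv_0k+\pp_j(\pp_jk_i-\pp_ik_j)$. Extend $k'$, $f'$, $f''$, and $\dd k$ by zero outside $B_{1/8}$ and convolve with the Newtonian kernel. This gives, on $B_{1/8}$,
\[
k=h+k_1+k_2,\qquad\Delta_0h=0,\qquad\int_{B_{1/8}}|k_1|^2\le CD,\qquad|k_2|\le CI_1\sigma .
\]
Since $\|k_2\|_{L^1(B_{1/8})}\le CD$ and $D\le1$, the mean value property gives $|h|^2\le C(1+F)$ on $B_{1/16}$.

\emph{Step 3: The good set.} Let $G$ be the set of $y\in B_{1/16}$ which are not in the bad set of $B_1$ and at which the Hardy-Littlewood maximal function of $\sigma$ is at most $\vep^{-2}$. Let $y\in G$. For $\rho\le\vep$ we have $\rho^{-m}\int_{B_\rho(y)}\sigma\le C\rho^2/\vep^2$. For $\vep\le\rho\le\frac1{12}$, Lemma \ref{Second} gives
\[
\rho^{-m}\int_{B_\rho(y)}\sigma\le C\rho^{-m}\int_{B_{3\rho}(y)}p\le CP(y,6\rho)+C\frac{\vep^2}{\rho^2}\bigl(F(y,6\rho)+1\bigr).
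\]
For larger $\rho$ we use $\int\sigma\le C$. Integrating against $\dd\rho/\rho$ and using \eqref{Good}, we obtain $I_2\sigma(y)\le C(1+F)$. Lemma \ref{Riesz} now gives
\[
\int_G|k-h|^2\le C(1+F)D .
\]

\emph{Step 4: The remaining set.} The set where the maximal function exceeds $\vep^{-2}$ has volume at most $C\vep^2D$. By \eqref{bEst}, the integral of $|\dd u|^2$ over its intersection with $B_{1/16}$ is at most $CD$. Combining this with \eqref{BadEst} and the bound on $h$ yields
\[
\int_{B_{1/16}\setminus G}\bigl(|k|^2+|h|^2\bigr)\le C(1+F)D .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{Clearing}}

We may assume $\eta\le1$. Fix $y\in B_{r/2}(x)\setminus\calB(x,r)$, and in Steps 1 and 2 write $F(s)=F(y,s)$ and $P(s)=P(y,s)$. By \eqref{Good} we have $F(s)\le C(1+\eta\ell)$ for $s\le r/2$. Set $\vartheta\coloneqq\vep^{1/11}$.

\emph{Step 1: Decay of the energy at $y$.} Since $r\ge\vep^{1/100}$, integrating \eqref{Mono2} gives, for small $\vep$,
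\begin{equation}\label{Almost}
F(s')\ge F(s)+2\int_s^{s'}P(\rho)\,\frac{\dd\rho}\rho-\vartheta\qquad\text{for }0<s\le s'\le\vep^{1/4}.
\end{equation}
Let $\vep^{3/4}\le s\le\frac12\vep^{1/4}$. The quantity $D$ at $(y,s)$ is at most $P(s)+\vep^{1/5}$. Proposition \ref{Harmonic} and the mean value property of $h$ give, for $\theta\le\frac1{32}$,
\[
F(\theta s)\le C\theta^2F(s)+C\theta^{-m}\Bigl((1+F(s))P(s)+\sqrt{F(s)P(s)}+\vartheta\Bigr).
\]
Fix $\theta$ so that $C\theta^2\le\frac14$. There is then a constant $c_1>0$ such that
\[
P(s)\le c_1\min\{1,F(s)\}\quad\Longrightarrow\quad F(\theta s)\le\tfrac12F(s)+C\vartheta .
\]
If instead $P(s)>c_1\min\{1,F(s)\}$, we use \eqref{Almost} and the inequality $P(\rho)\ge2^{-m}P(s)$ on $[s,2s]$. This gives $F(2s)\ge F(s)+c_2\min\{1,F(s)\}-\vartheta$. In either case, using \eqref{Almost} again,
\begin{equation}\label{Iterate}
F(\theta s)\le F(2s)-c_3\min\{1,F(2s)\}+C\vartheta,\qquad c_3\in(0,\tfrac12].
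\end{equation}

Between the radii $\vep^{1/4}$ and $\vep^{3/4}$ we can apply \eqref{Iterate} at least $c_4\ell$ times in succession. If $\eta$ and $\vep$ are small, the first half of these steps brings $F$ below $1$. During the second half it decays geometrically, up to an error $C\vartheta$. By \eqref{Almost} there is therefore $a_1\in(0,\frac14)$ such that
\begin{equation}\label{Decay}
F(s)\le\vep^{a_1}\qquad\text{for all }s\le\vep^{3/4}.
\end{equation}

\emph{Step 2: The potential energy near $y$.} Let $s_1\coloneqq\vep^{1-a_1/(2m)}$. By \eqref{Decay}, every ball $B\subset B_{s_1}(y)$ of radius $\vep$ satisfies $\vep^{-m}\int_Be\le\vep^{a_1/2}$. After rescaling $B$ to unit size we thus have $\|a\|_{L^{N/2}}\le C\|a\|_{L^N}\le C\vep^{a_1/(2N)}$. Apply H\"older's inequality and the embedding $H^1\subset L^{2N/(N-2)}$ to $\dd u$ and to $a$, which is a Lipschitz function of $u$. Scaling back, we find
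\begin{equation}\label{Cubic}
\int_B\Bigl(a|\dd u|^2+\frac{a^3}{\vep^2}\Bigr)\le C\vep^{a_1/(2N)}\int_B(e+p).
\end{equation}
Let $\chi$ be a cutoff function for $B_{s_1/4}(y)$ in $B_{s_1/3}(y)$. Pairing $f$ with $\chi^2wu$ gives
\[
\int\chi^2\Bigl(\frac{|\dd w|^2}2+\frac{w^2|u|^2}{\vep^2}\Bigr)=\int\chi^2w\bigl(|\dd u|^2+\ip{f,u}\bigr)-\int\chi w\ip{\dd\chi,\dd w}.
\]
Note that $w\le a$ and $w^2=w^2|u|^2+w^3\le w^2|u|^2+a^3$. Young's inequality, \eqref{Cubic}, and \eqref{pEst} then give, for some $a_2>0$,
\begin{equation}\label{Pot}
\int_{B_{s_1/4}(y)}V\le C\int_{B_{s_1}(y)}\bigl(\vep^{a_2}e+\vep^2|f|^2\bigr).
\end{equation}

\emph{Step 3: Conclusion.} Sum \eqref{Pot} over a maximal $s_1/4$-separated set of points $y\in B_{r/2}(x)\setminus\calB(x,r)$, and use \eqref{BadEst} on the bad set. With $F=F(x,r)\le\ell$ and $Q=Q(x,r)$ we obtain
\[
P(x,r/2)\le C\bigl(\vep^{a_2}F+\ell Q\bigr).
\]
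Since $r\le\ell^{-1}$, the quantity $D$ at $(x,r/2)$ is at most $C(\ell^{-2}F+\ell Q)$. The right-hand side of \eqref{HarmEst} at $(x,r/2)$ is then at most
\[
C\bigl(\ell D+F/\ell\bigr)\le C\bigl(F/\ell+\ell^2Q\bigr).
\]
This is the assertion of the theorem. \qed

\section{Energy Decompositions}\label{Sec:Decomp}

From now on $u=u_\vep$ is as in Theorem \ref{Main}. We pass to subsequences without comment. Constants may depend on $M_0$, $\alpha$, $\beta$, $Y$, and an upper bound for the times considered. We write $\bd$ for the exterior derivative on $M\times(0,\infty)$.

\subsection{Compactness}

By \eqref{IdE} and \eqref{Energy}, the functions $t\mapsto\mu_\vep^t(\chi)$ have locally bounded variation, uniformly in $\vep$. By Helly's theorem we may assume that $\mu_\vep^t\rightharpoonup\mu^t$ for all $t\ge0$. Set $\mu\coloneqq\mu^t\dd t$.

Let $X$ be a smooth vector field on $M$. In \eqref{Jac2}, multiply $X$ by a Lipschitz approximation of $\mathbf 1_{(t_1,t_2)}$ with transition layers of width $\vep^{a_0/2}$. By the Cauchy-Schwarz inequality the layers contribute $O(\vep^{a_0/4}\ell)$. Hence, for each $\lambda>0$ and uniformly in $t_1,t_2$,
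\begin{equation}\label{Equi}
\Bigl|\int_{t_1}^{t_2}\!\!\int_MK(X)\Bigr|\le C\|X\|_\infty\Bigl(\lambda+\frac{t_2-t_1}\lambda\Bigr)+o(1).
\end{equation}
By \eqref{IdJ}, \eqref{Jac1}, and the Arzel\`a-Ascoli argument, $Ju(\cdot,t)\to J^t$ in distributions, locally uniformly in $t\ge0$, and $J^t$ is continuous in $t$. By (B), $J^t/\pi$ is an integral cycle and $|J^t|\le\mu^t$. This proves item \ref{I1} of Theorem \ref{Main}.

Applying (B) in space-time, we also have
\[
\bd u^1\wedge\bd u^2=Ju+\dd t\wedge K\longrightarrow\bJ=J_*+\dd t\wedge K_*,
\]
where $J_*$ is the measure with time slices $J^t$ and $\bJ/\pi$ is an integral cycle of dimension $N-1$. Let $\omega$ be the limit of the measures $|\pp_tu|^2/\ell$. By \eqref{Jac2}, $|K_*|\le C(\lambda\omega+\mu/\lambda)$ for every $\lambda>0$. Letting $\lambda\to0$ on $\mu$-null sets shows that
\begin{equation}\label{AC}
|\bJ|\ll\mu .
\end{equation}

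\subsection{The phase}

Let $\tilde k\coloneqq(u\times\bd u)/\max\{|u|,1\}$. For every space-time vector $Z$ we have
\begin{equation}\label{ktilde}
|\tilde k(Z)|\le|\bd u(Z)|,\qquad|u\times\bd u-\tilde k|\le|w||\bd u| .
\end{equation}
Hence $\ell^{-1/2}\tilde k$ converges weakly in $L^2$, on bounded time intervals, to a $1$-form $\Xi$. Since $\|w(\cdot,t)\|_{L^2}\le C\vep\sqrt\ell$, the forms $\ell^{-1/2}u\times\bd u$ have the same limit in distributions.

The Jacobians converge without any normalization, so $\bd\Xi=0$. Therefore $\Xi=\bd\phi+\gamma$ for a function $\phi$ and a time-independent harmonic $1$-form $\gamma$ on $M$. Set $\xi\coloneqq\dd\phi+\gamma$. Dividing \eqref{IdC} by $\sqrt\ell$ and passing to the limit gives
\begin{equation}\label{Heat}
\alpha\bigl(\pp_t\phi+\xi(Y)\bigr)=\dv\xi=\Delta\phi .
\end{equation}
In particular $\phi$ is smooth for $t>0$. By \eqref{IdJ} and \eqref{Equi}, the maps $t\mapsto\ell^{-1/2}ju(\cdot,t)$ are asymptotically equicontinuous with values in distributions. Thus
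\begin{equation}\label{jLimit}
\ell^{-1/2}ju(\cdot,t)\to\xi(\cdot,t)\quad\text{in distributions, for every }t>0 .
\end{equation}

We now subtract the contribution of the phase. Define
\[
\nu^t\coloneqq\mu^t-\tfrac12|\xi|^2\vol_g,\qquad\nu\coloneqq\nu^t\dd t,\qquad
\bS\coloneqq\lim_{\vep\to0}\frac{\bd u\otimes\bd u}{\ell}-\Xi\otimes\Xi ,
\]
and let $S$ be the spatial block of the tensor valued measure $\bS$. By \eqref{ktilde} and weak lower semicontinuity,
\begin{equation}\label{PSD}
\bS\ge0,\qquad\tr S\le2\nu .
\end{equation}
Equation \eqref{Heat} and $\dd\xi=0$ imply
\begin{align*}
\pp_t\tfrac12|\xi|^2&=-\alpha\,\Xi(\pp_t+Y)\,\pp_t\phi+\dv(\pp_t\phi\,\xi),\\
\dv\bigl(\tfrac12|\xi|^2g-\xi\otimes\xi\bigr)&=-\alpha\,\Xi(\pp_t+Y)\,\xi .
\end{align*}
Subtracting these from the limits of \eqref{IdE} and \eqref{IdS}, we obtain in $M\times(0,\infty)$
\begin{align}
\pp_t\nu&=-\alpha\,\bS(\pp_t+Y,\pp_t)+\dv\bS(\pp_t,\cdot),\label{LimE}\\
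-\dv(\nu g-S)&=\alpha\,\bS(\pp_t+Y,\cdot)-\beta K_* ,\label{LimS}
\end{align}
where the free argument is a spatial vector.

The measures $|\pp_tu||\dd u|/\ell$ give uniformly small mass to short time intervals. Integrating \eqref{IdE} and using lower semicontinuity for the term $\chi|\pp_tu|^2$, we therefore have for all $0<t_1<t_2$ and $\chi\ge0$
\begin{equation}\label{LimE2}
\nu^{t_2}(\chi)-\nu^{t_1}(\chi)\le-\int_{M\times(t_1,t_2)}\bigl(\alpha\chi\,\bS(\pp_t+Y,\pp_t)+\bS(\pp_t,\nabla\chi)\bigr).
\end{equation}
By \eqref{PSD}, $\nu^t\ge0$ for almost every $t$. Letting $t_2\searrow t_1$ along such times in \eqref{LimE2} shows that $\nu^t\ge0$ for every $t>0$. Since $|J^t|\le\mu^t$ and $|J^t|$ is singular with respect to the volume, it follows that $|J^t|\le\nu^t$. This proves item \ref{I2}. In the same way \eqref{AC} improves to $|\bJ|\ll\nu$.

\subsection{The lower density bound}

\begin{proposition}\label{Density}
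Let $\eta$ be the constant of Theorem \ref{Clearing}. For almost every $t>0$ and $\nu^t$-almost every $x$,
\begin{equation}\label{LowerDensity}
\liminf_{\rho\to0^+}\frac{\nu^t(B_\rho(x))}{\rho^m}\ge\frac\eta{2\cdot8^m}.
\end{equation}
\end{proposition}

\begin{proof}
We use two length scales and one time scale,
\[
r\coloneqq\ell^{-3},\qquad\delta\coloneqq\ell^{-4},\qquad\tau\coloneqq\delta^{2N+4}.
\]
By \eqref{Energy}, Fubini's theorem, and Fatou's lemma, for almost every $t$ there is a subsequence along which \ref{DGP} holds at time $t$ and
\begin{equation}\label{GoodTime}
\int_{M\times\{t\}}|\pp_tu|^2+\frac1\tau\int_t^{t+\tau}\!\!\int_M|\pp_tu|^2\le C\ell .
\end{equation}
We fix such a time and such a subsequence, and allow constants to depend on them. This is legitimate because \eqref{LowerDensity} concerns only the limit $\nu^t$. Unless averaged, all quantities are evaluated at time $t$. In particular $\|f\|^2_{L^2}\le C\ell^3$.

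A bar denotes the time average against a weight $\psi\ge0$ supported in $(t,t+\tau)$, with $\int\psi=1$, $\psi\le C/\tau$, and $|\psi'|\le C/\tau^2$. Let $\bar\mu$ and $\bar\kappa$ be the measures on $M$ with densities $\bar e/\ell$ and $(\bar e+\overline{|\pp_tu|^2})/\ell$. Then $\bar\kappa(M)\le C$. By \eqref{IdE} and \eqref{GoodTime},
\begin{equation}\label{Close}
|\bar\mu(\chi)-\mu_\vep^t(\chi)|\le C\tau\|\chi\|_{C^{0,1}} .
\end{equation}

\emph{Step 1: Monotonicity above the scale $\delta$.} Averaging \eqref{IdS} and applying \eqref{Jac2} to $\psi X$ gives
\begin{equation}\label{FirstVar}
\Bigl|\frac1\ell\int_M\overline T:\nabla X\Bigr|\le C\int_M|X|\,\dd\bar\kappa+C\vep^{a_0/2}\|X\|_{C^{0,1}} .
\end{equation}
Fix $\Lambda\ge1$. Let $G^0_\vep$ be the set of $x$ such that $\bar\kappa(B_s(x))\le\Lambda\bar\mu(B_s(x))$ for all $s\le s_0$. By the Besicovitch covering theorem, $\bar\mu(M\setminus G_\vep^0)\le C/\Lambda$.

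Let $\varphi$ be smooth and non-increasing, with $\varphi=1$ on $[0,\frac12]$ and $\varphi=0$ on $[1,\infty)$. For $x\in G_\vep^0$ write $\varrho=\dist(x,\cdot)$ and $I(s)=\int\varphi(\varrho/s)\,\dd\bar\mu$. By the layer cake formula, $\int\varphi(\varrho/s)\,\dd\bar\kappa\le\Lambda I(s)$. Take $X=\varphi(\varrho/s)\varrho\nabla\varrho$ in \eqref{FirstVar}. Since $\tr T\ge me$ and $T\le eg$, we obtain
\[
(m-Cs^2)I(s)-sI'(s)\le C\Lambda sI(s)+C\vep^{a_0/2}.
\]
Hence there is $\rho_\Lambda>0$, independent of $\vep$, such that
\[
s^{-m}I(s)\le2\rho^{-m}I(\rho)+o(1)\qquad\text{for }\delta\le s\le\rho\le\rho_\Lambda ,
\]
uniformly in $x$, $s$, and $\rho$. By \eqref{Close} the same holds with $\mu_\vep^t$ in place of $\bar\mu$.

Let $G_\vep$ be the $\delta$-neighbourhood of $G_\vep^0$. Applying \eqref{Close} to $\min\{1,\dist(\cdot,G_\vep^0)/\delta\}$ gives
\begin{equation}\label{Exceptional}
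\mu_\vep^t(M\setminus G_\vep)\le C/\Lambda+o(1).
\end{equation}
For $x\in G_\vep$, comparison with a point of $G_\vep^0$ within distance $\delta$ gives
\begin{equation}\label{Propagate}
\frac{\mu_\vep^t(B_s(x))}{s^m}\le2\cdot4^m\,\frac{\mu_\vep^t(B_{2\rho}(x))}{\rho^m}+o(1)\qquad\text{for }\delta\le s\le\frac\rho4,\quad\rho\le\rho_\Lambda .
\end{equation}
In particular,
\begin{equation}\label{Upper}
\mu_\vep^t(B_s(x))\le C_\Lambda s^m\qquad\text{for }x\in G_\vep\text{ and }s\ge\delta .
\end{equation}

\emph{Step 2: The current above the scale $\delta$.} Let $e^{s\Delta}$ be the heat semigroup on forms, and set $\mathcal S\coloneqq e^{\delta^2\Delta}$. We use the standard Gaussian bounds for its kernel and for the derivatives of its kernel. In particular $\mathcal S$ maps $L^1$ to $L^\infty$ with norm at most $C\delta^{-N}$. We claim that
\begin{equation}\label{Low}
\int_{G_\vep}\bigl|\ell^{-1/2}\mathcal Sk-\xi\bigr|^2\longrightarrow0 .
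\end{equation}
Since $\|k-ju\|_{L^1}\le C\vep\ell$, we may replace $k$ by $ju$. Let $\mathcal P$ be the orthogonal projection onto closed $1$-forms. The Hodge decomposition reads
\[
\mathcal Sju=\mathcal P\mathcal Sju+B,\qquad B\coloneqq2\int_{\delta^2}^\infty\dd^*e^{s\Delta}Ju\,\dd s .
\]

The kernel of $Ju\mapsto B$ is bounded by $C(\dist(x,y)+\delta)^{1-N}$ and has Lipschitz constant at most $C\delta^{-N}$. By \eqref{Jac1} and the Cauchy-Schwarz inequality,
\[
|B(x)|^2\le C\int_M\frac{\dd\mu_\vep^t(y)}{(\dist(x,y)+\delta)^m}\int_M\frac{\dd\mu_\vep^t(y)}{(\dist(x,y)+\delta)^N}+o(1).
\]
By \eqref{Upper} the first integral is at most $C_\Lambda|\log\delta|$ on $G_\vep$. The second has $L^1$ norm at most $C|\log\delta|$. Thus
\[
\int_{G_\vep}|B|^2\le C_\Lambda(\log\ell)^2=o(\ell).
\]

For the closed part, \eqref{IdJ} and \eqref{GoodTime} give
\[
\|\mathcal S(ju-\overline{ju})\|_{L^2}\le C\delta^{-N-1}\tau\ell\longrightarrow0 .
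\]
Now average \eqref{IdC} in time. By \eqref{ktilde} and \eqref{GoodTime}, $\overline{u\times D_tu}$ is the sum of a function with $L^2$ norm at most $C\sqrt\ell$ and a function with $L^1$ norm at most $C\vep\ell$. Integrating by parts in time gives $\|\overline{\pp_tw}\|_{L^2}\le C\vep\sqrt\ell/\tau$. Therefore
\[
\|\dv\mathcal S\overline{ju}\|_{L^2}\le C\sqrt\ell .
\]
The harmonic part of $\overline{ju}$ is also $O(\sqrt\ell)$, because $\|\overline{ju}\|_{L^1}\le C\sqrt\ell$. Hence $\ell^{-1/2}\mathcal P\mathcal S\overline{ju}$ is bounded in $H^1$, and $\ell^{-1/2}\mathcal P\mathcal Sju$ is precompact in $L^2(M)$. By \eqref{jLimit} its limit is $\mathcal P\xi=\xi$. This proves \eqref{Low}.

\emph{Step 3: The current below the scale $\delta$.} Let
\[
L_\vep\coloneqq\{x\in M:\ \mu_\vep^t(B_r(x))\le\eta r^m\}.
\]
For $x\in L_\vep$ let $h$ be given by Theorem \ref{Clearing}, and let $\chi$ be a cutoff function for $B_{r/100}(x)$ in $B_{r/64}(x)$. Since $r/\delta=\ell$, the Gaussian bounds give
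\[
|\mathcal S((1-\chi)k)|\le C\delta^{-N}e^{-c\ell^2}\sqrt\ell\qquad\text{on }B_{r/200}(x).
\]
Interior estimates for $h$ give
\[
\|(I-\mathcal S)(\chi h)\|_{L^2}\le C\delta\|\chi h\|_{H^1}\le C\ell^{-1}\|h\|_{L^2(B_{r/32}(x))}.
\]
Finally, $\|(I-\mathcal S)(\chi(k-h))\|_{L^2}\le\|\chi(k-h)\|_{L^2}$. We sum over a maximal $r/200$-separated subset of $L_\vep$. The corresponding balls of radius $r$ have bounded overlap, so Theorem \ref{Clearing} yields
\[
\int_{L_\vep}\Bigl(|k-\mathcal Sk|^2+\bigl|e-\tfrac12|k|^2\bigr|\Bigr)\le C\int_M\Bigl(\frac e\ell+\ell^2r^2|f|^2\Bigr)+o(1)\le C .
\]
Together with \eqref{Low} this shows that
\begin{equation}\label{Diffuse}
\int_{L_\vep\cap G_\vep}\Bigl|\frac e\ell-\frac{|\xi|^2}2\Bigr|\longrightarrow0 .
\end{equation}

\emph{Step 4: Conclusion.} Let $\lambda_1$ and $\lambda_2$ be subsequential limits of $\mu_\vep^t\rest(G_\vep\setminus L_\vep)$ and $\mu_\vep^t\rest(M\setminus G_\vep)$. By \eqref{Diffuse} and \eqref{Exceptional},
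\[
\nu^t\le\lambda_1+\lambda_2,\qquad\lambda_2(M)\le C/\Lambda .
\]
Every $x\in\spt\lambda_1$ is a limit of points $x_\vep\in G_\vep\setminus L_\vep$. Applying \eqref{Propagate} at $x_\vep$ with $s=r$ and letting $\vep\to0$ gives
\[
\eta\le2\cdot4^m\rho^{-m}\mu^t\bigl(\overline{B_{2\rho}(x)}\bigr)\qquad\text{for all }\rho\le\rho_\Lambda .
\]
Since $\xi(\cdot,t)$ is bounded, \eqref{LowerDensity} holds at $x$. The set where \eqref{LowerDensity} fails therefore has $\nu^t$-measure at most $C/\Lambda$. As $C$ does not depend on $\Lambda$, we conclude by letting $\Lambda\to\infty$.
\end{proof}

\section{Analysis of Limiting Measures}\label{Sec:Limit}

In this section we prove items \ref{I3}, \ref{I4}, and \ref{I5} of Theorem \ref{Main}, and then Theorem \ref{Vanishing}.

\subsection{Rectifiability}

By \eqref{PSD} we can write $\nu g-S=A\nu$, where $A$ is symmetric, $-I\le A\le I$, and $\tr A\ge m$. Since $\bS\ge0$ and $S\ll\nu$, the mixed components of $\bS$ are absolutely continuous with respect to $\nu$. So is $K_*$. Hence the right-hand side of \eqref{LimS} has a density with respect to $\nu=\nu^t\dd t$.

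Test \eqref{LimS} with products of a function of $t$ and a vector field from a countable dense family. This shows that $\dv(A\nu^t)$ is a Radon measure for almost every $t$. By Proposition \ref{Density} and (C), for almost every $t$ we have $\nu^t=\Theta\calH^m\rest\Sigma^t$ with $\Sigma^t$ rectifiable, and $\Theta\ge\eta_*$ for a dimensional multiple $\eta_*$ of $\eta$. Moreover, $A$ is the projection onto the tangent plane of $\Sigma^t$. Equivalently,
\begin{equation}\label{Normal}
S(X,X')=\ip{X^\perp,X'^\perp}\,\nu .
\end{equation}
Since $|J^t|\le\nu^t$, the rectifiable set carrying $J^t$ is contained in $\Sigma^t$ up to a null set, and the two sets have the same tangent planes almost everywhere on it. This proves item \ref{I3}.

\subsection{The velocity}

Consider the density of $\bS$ with respect to its trace. It is a positive semi-definite matrix whose spatial block is, by \eqref{Normal}, a multiple of the normal projection. Its mixed components therefore vanish on tangent vectors, and its Schur complement is non-negative. Hence there is a normal vector field $v$ such that
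\begin{equation}\label{Velocity}
\bS(\pp_t,X)=-\ip{v,X}\,\nu,\qquad\bS(\pp_t,\pp_t)\ge|v|^2\nu .
\end{equation}
By \eqref{Energy}, $v\in L^2(\nu)$ on bounded time intervals. Equation \eqref{LimE} becomes
\begin{equation}\label{Transport}
\pp_t\nu+\dv(v\nu)=\varsigma,\qquad\varsigma\coloneqq\alpha\ip{Y,v}\nu-\alpha\,\bS(\pp_t,\pp_t),
\end{equation}
where $\varsigma$ is a Radon measure. Thus $v$ is the velocity of the energy. The next lemma shows that it is also the velocity of the Jacobian. The blow-up argument is the one used for $L^2$-flows in \cite{MR}.

\begin{lemma}\label{Same}
We have $K_*=-\iota_vJ_*$.
\end{lemma}

\begin{proof}
Recall that $|\bJ|$ is $(N-1)$-rectifiable in $M\times(0,\infty)$ and that $|\bJ|\ll\nu$. By differentiation of measures, $|\bJ|$-almost every point $z$ has the following properties:
\begin{itemize}
\item the measure $|\bJ|$ has an approximate tangent plane $\Pi$ at $z$, and the polar of $\bJ$ at $z$ is the wedge product of two conormals of $\Pi$;
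\item $z$ is a $\nu$-Lebesgue point of $v$ and of $\dd|\bJ|/\dd\nu$, and the latter is positive at $z$;
\item $|\varsigma|(B_\rho(z))=O(\nu(B_\rho(z)))$ as $\rho\to0$, for space-time balls $B_\rho(z)$.
\end{itemize}
Work in normal coordinates at such a point. The dilates of $\nu$ by the factor $1/\rho$, multiplied by $\rho^{1-N}$, converge to a positive multiple of $\calH^{N-1}\rest\Pi$. Test \eqref{Transport} with $\rho^{2-N}\chi(\cdot/\rho)$, where $\chi\in C_c^\infty(\R^{N+1})$. The contribution of $\varsigma$ is $O(\rho)$, so in the limit
\[
\int_\Pi\bigl(\pp_t\chi+\dd\chi(v(z))\bigr)\,\dd\calH^{N-1}=0 .
\]
Since $\chi$ is arbitrary, the vector $\pp_t+v(z)$ lies in $\Pi$. Hence $\iota_{\pp_t+v}\bJ=0$. The spatial part of this identity is $K_*+\iota_vJ_*=0$.
\end{proof}

\subsection{The law of motion}

Since $\iota_v(n^1\wedge n^2)=\calR v$, Lemma \ref{Same} says that $K_*=-\frac{\pi q}\Theta\calR v\,\nu$. Insert this, \eqref{Normal}, and \eqref{Velocity} into \eqref{LimS}. For almost every $t$ and every smooth $X$ we obtain
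\begin{equation}\label{Curvature}
\int_M\dv_{\Sigma^t}X\,\dd\nu^t=-\int_M\Bigl\langle\alpha(v-Y^\perp)-\beta\frac{\pi q}\Theta\calR v,\,X\Bigr\rangle\,\dd\nu^t .
\end{equation}
Thus $\nu^t$ has a generalized mean curvature $H$, given by \eqref{Law}. It is normal and belongs to $L^2(\nu^t)$. Since $\alpha>0$, equation \eqref{Law} determines $v$ uniquely. This proves item \ref{I4}.

Taking the inner product of \eqref{Law} with $v$ gives $\ip{H,v}=\alpha|v|^2-\alpha\ip{Y,v}$. Hence \eqref{Brakke} follows from \eqref{LimE2} and \eqref{Velocity}. Finally, \eqref{IdJ} gives $\pp_tJ_*=\dd K_*$ in the limit, which by Lemma \ref{Same} is the transport equation in item \ref{I5}. This completes the proof of Theorem \ref{Main}. \qed

\subsection{Vanishing damping}

\begin{proof}[Proof of Theorem \ref{Vanishing}]
To a solution with $\beta_\vep=1$ satisfying \eqref{H0} we associate the pair
\[
\mathcal X(u)\coloneqq\bigl(\calE_\vep(u^0)/\ell,\ (Ju(\cdot,t))_{t\ge0}\bigr).
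\]
Let $\{\zeta_i\}$ be a $C^1$-dense sequence of smooth $2$-forms. We measure the distance between two pairs $(E,J)$ and $(\hat E,\hat J)$ by
\[
|E-\hat E|+\sum_{i\ge1}2^{-i}\min\Bigl\{1,\sup_{t\le i}\bigl|J^t(\zeta_i)-\hat J^t(\zeta_i)\bigr|\Bigr\}.
\]
For $b>0$ let $\mathcal K_b$ be the set of pairs $(\mu^0(M),(J^t)_{t\ge0})$ which arise in Theorem \ref{Main} with $\beta=1$ and $\alpha\le b$.

\emph{Step 1: Choice of $\alpha_*$.} For each integer $j\ge1$ there is $\vep_j>0$ with the following property: for every solution with $\vep\le\vep_j$ and $\alpha_\vep\in[1/j,1]$, the pair $\mathcal X(u)$ lies within distance $1/j$ of $\mathcal K_{2\alpha_\vep}$. Otherwise there would be a sequence of counterexamples with $\vep\to0$ and $\alpha_\vep\to\alpha\in[1/j,1]$. By Theorem \ref{Main} and the locally uniform convergence proved in Section \ref{Sec:Decomp}, a subsequence would converge to an element of $\mathcal K_\alpha$. This is a contradiction, because $\mathcal K_\alpha\subset\mathcal K_{2\alpha_\vep}$ for small $\vep$.

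We may take $\vep_j$ strictly decreasing to $0$, and we set $\alpha_*(\vep)\coloneqq1/j$ on $(\vep_{j+1},\vep_j]$. For a sequence $u_\vep$ as in the theorem there are then limit flows $(\nu_i^t,J_i^t)$ given by Theorem \ref{Main}, with damping $\alpha_i\to0$, whose pairs have distance $o(1)$ from $\mathcal X(u_{\vep})$. Estimate \eqref{Jac1} uses only the energy at time $t$, so it bounds the Jacobians in $(C^{0,1})^*$ uniformly for $\alpha_\vep\le1$. It therefore suffices to prove the conclusion for the sequence $J_i^t$.

\emph{Step 2: The limit $\alpha_i\to0$.} For almost every $t$, with $n=n^1\wedge n^2$, define
\[
\calV_i^t\coloneqq\Bigl(\frac{\Theta+\pi q}2\,\delta_n+\frac{\Theta-\pi q}2\,\delta_{-n}\Bigr)\calH^m\rest\Sigma_i^t .
\]
This is an oriented varifold, since $\Theta\ge\pi q$. Its weight is $\nu_i^t$ and its first moment is $J_i^t$. By \eqref{Energy} and \eqref{Velocity}, on bounded time intervals,
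\[
\nu_i^t(M)\le e^{C\alpha_i}\mu_i^0(M),\qquad\alpha_i\iint|v_i|^2\,\dd\nu_i^t\dd t\le C,
\]
with $C$ independent of $i$. Item \ref{I5} of Theorem \ref{Main}, combined with \eqref{Curvature} for $X=\dd^*\zeta$, gives
\[
J_i^t(\zeta)-J_i^0(\zeta)=-\int_0^t\!\!\int\dv_n(\dd^*\zeta)\,\dd\calV_i^s\dd s+\alpha_i\int_0^t\!\!\int_M\ip{Y^\perp-v_i,\dd^*\zeta}\,\dd\nu_i^s\dd s .
\]
The last term is $O(\sqrt{\alpha_i})$. Along a subsequence, $J_i^t\to J^t$ locally uniformly in $t$, and $\calV_i^t\dd t\rightharpoonup\calV^t\dd t$ for a measurable family $\calV^t$ obeying the stated mass bound. By the Federer-Fleming closure theorem each $J^t/\pi$ is an integral cycle, and $J^t$ obeys the same mass bound.

Passing to the limit gives the second equality in \eqref{GBCF} for all $t$, and the first for almost every $t$. At the remaining times we redefine $\calV^t$ to be the oriented varifold induced by $J^t$. This completes the proof.
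\end{proof}

\end{document}
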